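# Dirichlet data on nearby hypersurfaces: lower bounds for all eigenfunctions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Quantum ergodic restriction theorems bound the restriction of an eigenfunction to a hypersurface from below, but only along a subsequence of density one. The obstruction is that the waves crossing the hypersurface from its two sides may cancel. We prove that they cannot cancel on several nearby hypersurfaces at once. (i) On any manifold, under a Poisson bracket condition that three hypersurfaces can satisfy, the Dirichlet data control the Cauchy data uniformly in the frequency. (ii) On an Anosov surface, the Dirichlet data of every high eigenfunction are uniformly bounded below on any non-geodesic arc, however short, together with any close parallel arc. Both results rest on (iii) a spectral gap for averages of Fourier integral operators, which is uniform in Planck's constant and stable under perturbation.

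## 1. Introduction

Let $M$ be a Riemannian manifold of dimension $d+1\ge2$, and let $-\Delta\phi=\lambda^2\phi$ with $\|\phi\|_{L^2}=1$. The restriction problem asks how much of $\phi$ is visible in its Dirichlet data $\phi|_H$ on a hypersurface $H$.

Toth and Zelditch [TZ1, TZ2] proved that the Dirichlet data equidistribute along a subsequence of density one, if the flow is ergodic and $H$ is asymmetric; see also [DZ]. They ask whether the exceptional subsequence is an artifact of the proof [TZ1], and whether lower bounds hold for the whole sequence [TZ3].

For *Cauchy* data, lower bounds for the whole sequence are known under geometric control [GL] and on negatively curved surfaces [GZ]. For Dirichlet data they are known on curved hypersurfaces of flat tori of dimension two and three [BR], and for certain joint eigenfunctions of integrable systems [WX]. In this article we remove the exceptional subsequence by using two or three nearby hypersurfaces in place of one.

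To state the results, let $Y\subset M$ be a compact two-sided hypersurface, possibly with boundary. Let $(y,s)$ be Fermi coordinates on a neighborhood $\Omega$ of $Y$. Let $B^*Y$ be the open unit coball bundle over the interior of $Y$, and put $\gamma(y,\eta)=\sqrt{1-|\eta|^2}$. Given $f_0,\dots,f_N\in C^\infty(Y)$, define the *sheets*
$$H_i^\epsilon=\{s=\epsilon f_i(y)\},\qquad H^\epsilon=H_0^\epsilon\cup\dots\cup H_N^\epsilon .$$

### 1.1. Dirichlet data control Cauchy data

**Definition 1.** Real functions $a_1,\dots,a_N$ on a symplectic manifold are *generating at* $\rho$ if the following holds. Every polynomial of degree at most three is, up to a constant, the third order Taylor polynomial at $\rho$ of an element of the Lie algebra that they generate under the Poisson bracket.

**Theorem 2.** *Suppose that the functions $(f_i-f_0)\gamma$ are generating at every point of a compact set $K\subset B^*Y$. Then there is $\epsilon_0>0$ with the following property. For $0<\epsilon<\epsilon_0$, for every symbol $b$ supported in $K$ and every $\delta>0$, there are $C,h_0>0$ such that*
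$$\|Op_h(b)(u|_Y)\|+\|Op_h(b)(h\partial_su|_Y)\|\le C\|u\|_{L^2(H^\epsilon)}+\frac Ch\|(h^2\Delta+1)u\|_{L^2(\Omega)}+\delta\|u\|_{L^2(\Omega)}$$
*for all $u\in H^2(\Omega)$ and $h<h_0$. For fixed $\epsilon$, the same holds for all smooth sheets sufficiently $C^\infty$-close to the $H_i^\epsilon$.*

There is no dynamical assumption. Some condition on the sheets is needed, however. By Dirichlet's approximation theorem, the Euclidean waves $e^{i\eta\cdot y/h}\sin(\gamma s/h)$ tend to zero on any finite family of parallel hyperplanes along a sequence $h\to0$.

**Proposition 3.** *Suppose that $Y$ lies in a coordinate patch and that $K$ avoids the zero section. Then there is a non-empty open set of $f\in C^\infty(Y)$ for which $\gamma$ and $f\gamma$ are generating on $K$. Thus Theorem 2 applies to the three sheets given by $0$, $1$ and $f$.*

### 1.2. Anosov surfaces

When the flow is chaotic, two sheets suffice and no genericity is needed.

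**Theorem 4.** *Let $M$ be a closed connected surface with Anosov geodesic flow, for instance a negatively curved one. Let $Y$ be a smooth arc. Suppose that at some interior point of $Y$ both the geodesic curvature and $f_1-f_0$ are non-zero. Then for every sufficiently small $\epsilon>0$ there are $c,\lambda_0>0$ such that every eigenfunction with $\lambda\ge\lambda_0$ satisfies*
$$\|\phi\|_{L^2(H_0^\epsilon)}+\|\phi\|_{L^2(H_1^\epsilon)}\ge c .$$

### 1.3. Applications

Taking $f_0=-1$, $f_1=1$ in Theorem 4 gives a uniform lower bound on the boundary of every thin tube around a non-geodesic arc. Taking $f_0=0$, $f_1=\pm1$ shows that, in a family of parallel non-geodesic arcs, those on which a given sequence of eigenfunctions tends to zero are isolated.

**Corollary 5.** *Let $M$ be closed. Suppose that finitely many configurations $(Y,K,H^\epsilon)$ as in Theorem 2 are given, and that every geodesic crosses one of the $Y$ at a point of the corresponding $K$. Then all high eigenfunctions are uniformly bounded below in $L^2$ of the union of the sheets. Such configurations exist on every closed manifold, with three sheets in each.*

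### 1.4. Sketch of proof

Small Dirichlet data on two sheets force the wave crossing $Y$ to be almost invariant under a Fourier integral operator. The underlying map is a short Hamiltonian step generated by $(f_i-f_0)\gamma$. By the bracket condition, words in these maps approximate any given canonical transformation on a small ball. So we must show that a sufficiently rich finite family of such operators has no almost invariant state.

We apply a random word $w$ of length a small multiple of $\log(1/h)$. On a cell slightly larger than the Planck scale, $w$ acts by a metaplectic operator. By Moyal's identity, the image of the cell correlates with the state only if the 1-jet of $w$ at that cell lies in a thin set.

We cannot rule this out for one cell, because we control the maps only to a fixed accuracy. We therefore take $n$ nearby cells together. Their 1-jets are made nearly independent by the *high* Taylor coefficients of $w$. The uncontrolled low coefficients are shared by all the cells, so their cost does not grow with $n$.

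### 1.5. Final introductory remarks

We do not settle the case of a single short arc, and we prove lower bounds rather than equidistribution. The local argument cannot work with two sheets. They give only one operator, and near a non-fixed point one obtains an invariant state by summing the orbit of a wave packet.

The use of random words of logarithmic length to prove a gap follows Bourgain and Gamburd [BG], although we need neither their Diophantine hypothesis nor a sum-product theorem. Stable gaps for classical random diffeomorphisms are proved in [DD]. The Lie algebra fact used in §5.3 is classical [SS]. Qualitative uniqueness from two hypersurfaces is studied in [FGJ].

## 2. Invariant states: Proof of Theorem 2

We use the semiclassical calculus of [Zw], and abbreviate "Fourier integral operator of order zero" to FIO. Microlocally in $B^*Y$, define the two crossing waves
$$v_\pm=\tfrac12Op_h(\gamma^{1/2})(u|_Y)\pm\tfrac12Op_h(\gamma^{-1/2})(hD_su|_Y).$$

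**Lemma 2.1.** *On compact subsets of $B^*Y$, the $v_\pm$ are bounded by $C(\|u\|+h^{-1}\|(h^2\Delta+1)u\|)$. Suppose that $u=u_h$ is bounded and $(h^2\Delta+1)u=o(h)$.*

*(a) In flow boxes through the two lifts of $B^*Y$, the semiclassical measure of $u$ is a constant multiple of $\nu_\pm\otimes dt$, where $\nu_\pm$ is the measure of $v_\pm$.*

*(b) If a geodesic segment crosses $Y$ and $Y'$ transversally, the corresponding waves satisfy $v'=Wv+o(1)$ microlocally. Here $W$ is an FIO with unimodular symbol that quantizes the Poincaré map.*

*Proof.* This is standard; see [Zw, Chapters 10 and 12], [DZ] and [GL]. Away from $|\eta|=1$, the equation decouples into two first order evolution equations in $s$, with initial data $v_\pm$. The energy estimate and Egorov's theorem give the bound and (a). Along the segment, $h^2\Delta+1$ is microlocally conjugate to $hD_{x_1}$. So $u$ becomes independent of $x_1$ modulo $o(1)$, and $v,v'$ are images of the same function under elliptic FIOs. Applying (a) at both ends shows that the symbol of $W$ has modulus one. ∎

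The following proposition is proved in §§3–5. We write $X_a$ for the Hamiltonian vector field of $a$.

**Proposition 2.2.** *Let $a_1,\dots,a_N$ be generating at $\rho$. Let $g_{i,\epsilon}$ be symplectic maps on a neighborhood $\mathcal O$ of $\rho$, with $g_{i,\epsilon}=\mathrm{id}+\epsilon X_{a_i}+O(\epsilon^2)$ in $C^\infty$. Then there are a neighborhood $\mathcal O'$ of $\rho$ and $\epsilon_0>0$ such that the following holds for $0<\epsilon<\epsilon_0$.*

*Let $G_i$ be FIOs with unimodular symbols quantizing the $g_{i,\epsilon}$. If $v_h$ is bounded and $G_iv_h=v_h+o(1)$ microlocally in $\mathcal O$ for all $i$, then $v_h=o(1)$ microlocally in $\mathcal O'$.*

*For fixed $\epsilon$, this remains true for all maps sufficiently close to the $g_{i,\epsilon}$.*

*Proof of Theorem 2.* If the estimate fails, there is a sequence with $\|u\|=1$, $(h^2\Delta+1)u=o(h)$ and $\|u\|_{L^2(H^\epsilon)}\to0$, whose left side is at least $\delta$.

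Apply Lemma 2.1(b) to $Y$ and $H_i^\epsilon$. The two crossing waves on $H_i^\epsilon$ add up to the weighted Dirichlet data there, so near $K$
$$W_i^+v_++W_i^-v_-=o(1).\tag{2.1}$$
Parametrize the sheets by $y$. Hamilton's equations show that $W_i^\pm$ quantizes a map of the form $\mathrm{id}\mp\epsilon X_{f_i\gamma}+O(\epsilon^2)$.

Eliminating $v_-$, we find that $v_+$ is invariant modulo $o(1)$ under
$$G_i=(W_0^+)^{-1}W_0^-(W_i^-)^{-1}W_i^+ .$$
This operator quantizes $\mathrm{id}-2\epsilon X_{(f_i-f_0)\gamma}+O(\epsilon^2)$. Cover $K$ by finitely many sets $\mathcal O'$ from Proposition 2.2. For small $\epsilon$ we get $v_+=o(1)$ near $K$, and then $v_-=o(1)$ near $K$ by (2.1). This is a contradiction. The statement on perturbed sheets follows from the last assertion of Proposition 2.2. ∎

*Proof of Corollary 5.* Suppose that the restrictions of a sequence tend to zero. The proof above and Lemma 2.1(a) show that its semiclassical measure vanishes near a point of every geodesic. This is impossible for an invariant probability measure.

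For existence, place a small disc through the base point of each unit covector, neither tangent nor orthogonal to it. Apply Proposition 3 and use the compactness of $S^*M$. ∎

## 3. A spectral gap for random Fourier integral operators

### 3.1. Statement

Put $D=2d$. Let $\mathcal G_k$ be the group of $k$-jets at $0$ of symplectic maps of $\mathbb R^D$ fixing $0$. Let $\mathcal J=\mathbb R^D\times\mathcal G_k$, a unimodular Lie group. We view $(x,J)\in\mathcal J$ as the jet of $x+J(\cdot)$.

A symplectic map $g$ defined near $x$ acts by composition:
$$g\cdot(x,J)=(g(x)-x,\,j_xg)\,(x,J).$$
Here $j_xg$ is the jet of $g(x+\cdot)-g(x)$. This action preserves Haar measure.

For a compact neighborhood $U$ of the identity and a Borel function $F\ge0$ on $\mathcal J$, put
$$\|F\|_U=\sup_{\xi\in\mathcal J}\frac1{|U|}\int_{U\xi}F .$$

Fix a finite symmetric generating set $\Sigma$ of $Sp(D,\mathbb Z)$. A *random FIO* is a random triple $(g,\hat g,A)$, taking finitely many values, with these properties:

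- $g$ is a symplectic embedding of a bounded open set $\mathcal D_g$, and $g^{\pm1}$ have bounded derivatives of all orders.
- $\hat g$ is an FIO quantizing $g$, microsupported in a compact subset of its graph, with $\|\hat g\|\le1$.
- $A$ is uniformly distributed on $\Sigma$.

Define $\mathcal A=\mathbb E\,\hat g$ and $PF(x,J)=\mathbb E\big[1_{\mathcal D_g}(x)F(g\cdot(x,J))\big]$.

**Theorem 3.1.** *There are $k$, $\eta_0>0$ and $c>0$, depending only on $d$ and $\Sigma$, with the following property. Suppose that*

1. *$\mathcal A$ is self-adjoint;*
2. *$\|dg(x)-A\|\le\eta_0$ on $\mathcal D_g$;*
3. *for some $U$, we have $\|PF\|_U\le8\|F\|_U$ for all $F\ge0$.*

*Then $\|\mathcal A\|\le1-c$ for all small $h$.*

The order in which the parameters are chosen is listed in §7. Multiplicative constants may depend on the random FIO, but exponents never do.

### 3.2. Propagation by words

Embed $L^2(\mathbb R^d)$ in $L^2(\mathbb R^D)$ by the unitary Bargmann transform onto its range, and extend operators by zero. Then $1_X$ denotes multiplication in phase space.

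Let $w=g_T\cdots g_1$ and $\hat w=\hat g_T\cdots\hat g_1$, with independent letters. Thus $\mathcal A^T=\mathbb E\,\hat w$. Fix $\Lambda\ge2$, depending only on $\Sigma$, with $\|dg^{\pm1}\|\le\Lambda-1$.

Choose $s_0>0$ so that the microsupports stay at distance $3s_0$ from the complements of the domains. Call $x$ *regular* for $w$ if, at every step, its orbit is at distance at least $s_0$ from the complement of the current domain. Regular points lie in a fixed bounded set, outside a neighborhood of which $\hat w$ is $O(h^\infty)$.

**Lemma 3.2.** *Let $Q$ be a cube with center $z$ and side $\rho\ge h^{1/2-\beta}$. Suppose that $R=D\Lambda^T\rho\le h^{2/5}$. Then $\hat w1_Q=O(h^\infty)$ unless $z$ is regular. If $z$ is regular, then*
$$\|(\hat w-\sigma\mathcal M)1_Q\|\le h^{1/6},$$
*where $|\sigma|\le2$ and $\mathcal M$ is a metaplectic operator quantizing the affine approximation of $w$ at $z$. Both $\hat w1_Q$ and $\mathcal M1_Q$ take values in $L^2(B(w(z),R))$ modulo $O(h^\infty)$.*

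*Proof.* The Bargmann kernel of $\hat g$ is $O(h^\infty)$ at distance $h^{1/2-\beta}$ from its microsupport. The same holds for the metaplectic factors and their graphs. Iterating gives the localization statements.

Now consider one step, at a point $x$ of the orbit. After removing the metaplectic factor, we have an FIO whose map is tangent to the identity at $x$. Near $x$ it is $Op_h(be^{iq/h})$, with $b$ a symbol and $q$ vanishing to third order at $x$. Cut this symbol off to $B(x,2R)$. There it differs from $b(x)$ by a function whose derivatives of order $j$ are $O((R^3/h+R)R^{-j})$. By the Calderón–Vaillancourt theorem, the error in one step is $O(h^{1/5})$. Sum over the $T=O(\log(1/h))$ steps. ∎

We also use Furstenberg's theorem [BL, Chapter III]. Since $Sp(D,\mathbb Z)$ is unbounded and strongly irreducible, there is $L>0$ such that
$$\tfrac1N\,\mathbb E\log|A_N\cdots A_1e|\to L$$
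uniformly over unit vectors $e$. Given a starting point, let $B_t$ be the derivative of $g_t$ along its orbit. Set $B_t=A_t$ once the orbit is no longer defined.

**Lemma 3.3.** *For each $\delta>0$ there are $\eta_0,c_\delta>0$ such that, for every unit vector $e$ and all $0\le s\le t\le T$,*
$$\mathbb P\big(\,\big|\log|B_t\cdots B_{s+1}e|-L(t-s)\big|>\delta T\,\big)\le Ce^{-c_\delta T}.$$

*Proof.* Choose $N$ large and then $\eta_0$ small. By hypothesis 2, the increment of the logarithm over $N$ steps has conditional expectation within $\delta N/2$ of $LN$. The increments are bounded, so Azuma's inequality applies. ∎

### 3.3. Decomposition by scales

Let $u$ be a unit vector and $\mu=|u|^2dz$. Dyadic cubes of side $r_0\in[h^{1/2-\beta},2h^{1/2-\beta})$ will be called *cells*.

Put $e_j=\min\{\frac\alpha2(1+\kappa)^j,\frac12-2\beta\}$, and let $J$ be the first index at which the second value is attained. Let $\rho_j\in[h^{e_j},2h^{e_j})$ be a power of two. Let $Q_j(x)$ be the dyadic cube of side $\rho_j$ containing $x$.

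Put $c_j=4^{j-J}c_J$. For $j<J$, let $X_j$ be the set of $x$ for which $j$ is the first index with
$$\mu(Q_{j+1}(x))\le h^{c_j}\mu(Q_j(x)).\tag{3.1}$$
Let $X_J$ be the remaining set, and put $u_j=1_{X_j}u$. Since $c_0+\dots+c_{j-1}\le c_j/3$,
$$\text{each }\rho_0\text{-cube contains at most }h^{-c_j/3}\text{ cubes of side }\rho_j\text{ that meet }X_j.\tag{3.2}$$

We claim that for each $j$ there is an even $T\le C_0\log(1/h)$ with
$$\langle\mathcal A^Tu_j,u_j\rangle\le Ch^{c'},\tag{3.3}$$
where $C_0$ and $c'>0$ depend only on $d$ and $\Sigma$.

This proves Theorem 3.1. Indeed, let $\Pi$ be the spectral projector onto $|\mathcal A|\ge1-c$, and suppose $u=\Pi u$. Then $\|\Pi u_j\|^2\le C(1-c)^{-T}h^{c'}$. If $c$ is small, this tends to zero for each $j$, contradicting $u=\sum_j\Pi u_j$.

We prove (3.3) in three cases. Each time we discard a random set $E_w\subset X_j$, using
$$|\langle\hat w1_{E_w}u,u_j\rangle|\le\mu(E_w)^{1/2}.$$
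For a $\rho_j$-cube $W$ with $\mu(W)>0$, let $\nu_W$ give mass $\mu(Q)/\mu(W)$ to the center of each cell $Q\subset W\cap X_j$. For $j<J$, (3.1) gives
$$\nu_W(B(x,\rho_{j+1}))\le3^Dh^{c_j}\quad\text{for all }x.\tag{3.4}$$

**Case 1: $j=J$.** Choose $e^{LT}\asymp h^{-12D\beta}$. Let $E_w$ be the union of the $\rho_J$-cubes in $X_J$ with regular center $z$ and $\|dw(z)\|\le e^{LT/2}$. By Lemma 3.3, $\mathbb E\,\mu(E_w)\le Ch^{c'}$.

The Bargmann kernel of a metaplectic operator with linear part $B$ is at most $Ch^{-d}\|B\|^{-1/2}$. So, for the other cubes $Q$ and any $\rho_J$-cube $Q'$, Lemma 3.2 and the Hilbert–Schmidt bound give
$$\|1_{Q'}\hat w1_Q\|\le h^{1/6}+C\rho_J^Dh^{-d}e^{-LT/4}\le Ch^{D\beta}.$$
Since $\Lambda^TR\ll\rho_0$, (3.2) shows that each cube interacts with $O(h^{-c_J/3})$ others, in either direction. Schur's test and $c_J\le\beta$ give (3.3).

**Case 2: $j<J$ and $e_j>\alpha$.** Choose $e^{LT}\asymp h^{-2\kappa}$. Then $R=D\Lambda^Tr_0\ll\rho_j$ and $\Lambda^{2T}\le h^{-\alpha/4}$. Let $E_w$ be the union of the cells in $X_j$ whose center $z$ is regular and has $w(z)$ within $R$ of $X_j$. The other cells contribute $O(h^\infty)$.

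If a $\rho_j$-cube $W$ contains a regular point, then $w(W)$ has diameter less than $\rho_0$. By (3.2) and the Cauchy–Schwarz inequality,
$$\nu_W(E_w)^2\le Ch^{-c_j/3}(\nu_W\otimes\nu_W)\{(x,y)\text{ regular}:|w(x)-w(y)|\le C\rho_j\}.$$
Pairs with $|x-y|\le\rho_{j+1}$ have mass $O(h^{c_j})$, by (3.4). For any other pair, Lemma 3.3 gives
$$|w(x)-w(y)|\ge e^{LT/2}\rho_{j+1}-C\Lambda^{2T}\rho_j^2\gg\rho_j$$
outside an event of probability $O(h^{c_*})$. Here $c_*>0$ does not depend on the $c_i$. Taking $c_J\le c_*$, we obtain $\mathbb E\,\nu_W(E_w)\le Ch^{c_j/3}$. Summing over $W$ gives (3.3).

**Case 3: $e_j\le\alpha$.** Put $\ell=\rho_j$ and choose
$$e^{LT}\asymp\ell^{-1+2\kappa}.\tag{3.5}$$
Since $\alpha\ll\beta$, each fixed power of $\Lambda^T$ below is $o(h^{-\beta/4})$. Put $R=D\Lambda^Tr_0$ and
$$\mathfrak m(y)^2=h^d+\mu(B(y,4R)).$$

For a cell $Q$ with center $z$, let $\mathcal M_Q(y,B)$ quantize $x\mapsto y+B(x-z)$. Let $S_Q$ be the set of $(y,B)\in\mathbb R^D\times Sp(D,\mathbb R)$, with $y$ in a fixed large ball and $\|B\|\le\Lambda^T$, such that
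$$|\langle\mathcal M_Q(y,B)1_Qu,u_j\rangle|>h^{\beta/2}\mu(Q)^{1/2}\mathfrak m(y).$$
Write $S^+$ for the neighborhood of radius $r=h^{d+4}$ of a set $S$. We claim that, for Haar measure,
$$|S_Q^+|\le h^{\beta/2}.\tag{3.6}$$

For fixed $B$, Moyal's identity and localization give
$$\int_{B(y_0,R)}|\langle\mathcal M_Q(y,B)1_Qu,u_j\rangle|^2\,dy\le Ch^d\mu(Q)\big(h^d+\mu(B(y_0,2R))\big).$$
Moving $(y,B)$ by $r$ changes the inner product by at most $h^{d+2}\mu(Q)^{1/2}$, which is less than half the threshold. By Chebyshev's inequality, the slice of $S_Q^+$ occupies a fraction at most $Ch^{d-\beta}R^{-D}\le Ch^\beta$ of the ball. The allowed matrices have volume $O(\Lambda^{CT})$. This proves (3.6).

Let $E_w$ be the union of the cells $Q\subset X_j$ with regular center $z$ and $(w(z),dw(z))\in S_Q$. By Lemma 3.2, every other cell with regular center contributes at most
$$3h^{\beta/2}\mu(Q)^{1/2}\mathfrak m(w(z)).$$
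The balls $B(w(z),4R)$ overlap $O(\Lambda^{2DT})$ times, and there are $O(h^{-d})$ cells. So these contributions total at most $h^{\beta/4}$.

It remains to bound $\mathbb E\,\nu_W(E_w)$. We use the following lemma, proved in §4.

**Lemma 3.4.** *Let $h^\alpha\le\ell\le2h^{\alpha/2}$ and let $T$ satisfy (3.5). Suppose that $x_0,\dots,x_n$ satisfy $\ell^{1+\kappa}/4\le|x_i-x_{i'}|\le D\ell$ for $i\ne i'$. Suppose that $S_1,\dots,S_n$ lie over a fixed bounded subset of $\mathbb R^D$ and satisfy (3.6). Then*
$$\mathbb P\big(x_0\text{ is regular and }(w(x_i),dw(x_i))\in S_i\text{ for }1\le i\le n\big)\le C\ell^{c''},$$
*where $c''>0$ depends only on $d$ and $\Sigma$.*

By Jensen's inequality, (3.4) and Lemma 3.4,
$$(\mathbb E\,\nu_W(E_w))^{n+1}\le\int\mathbb P(x_0,\dots,x_n\in E_w)\,d\nu_W^{\otimes(n+1)}\le Ch^{c_j}+C\ell^{c''}.$$
Summing over $W$ gives (3.3), and completes the proof of Theorem 3.1. ∎

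## 4. Clusters of nearby points: Proof of Lemma 3.4

Put $y_i=x_i-x_0$.

### 4.1. Distortion

Apply Lemma 3.3 at $x_0$, with $\delta=\kappa L/10$. Outside an event of probability $O(\ell^{c''})$,
$$\|B_t\cdots B_{s+1}\|\le C\ell^{-\kappa/10}e^{L(t-s)},\qquad |B_T\cdots B_1(y_i-y_{i'})|\ge\ell^{\kappa/10}e^{LT}|y_i-y_{i'}|$$
for all $s\le t\le T$ and all $i,i'$. Assume that these bounds hold and that $x_0$ is regular.

Let $w_t=g_t\cdots g_1$. For $\varrho\le\ell^{1-\kappa}$, define $\psi_t(y)=w_t(x_0+\varrho y)-w_t(x_0)$ on the unit ball. While $\psi_{t-1}$ is small,
$$\psi_t=B_t\psi_{t-1}+O(\|\psi_{t-1}\|^2)\quad\text{in }C^{k+2}.$$
Since $\varrho e^{LT}\le C\ell^\kappa$, induction and summation of a geometric series give
$$\|\psi_t-\varrho B_t\cdots B_1y\|_{C^{k+2}}\le C\ell^{-3\kappa/10}(\varrho e^{Lt})^2 .$$

Taking $\varrho=\ell^{1-\kappa}$, we see that $w$ is defined on $B(x_0,\ell^{1-\kappa})$, and that there
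$$|\partial^aw|\le C\ell^{-(1-\kappa)|a|},\qquad|a|\le k+2.\tag{4.1}$$
Taking $\varrho=D\ell$, we get, for $i\ne i'$,
$$|w(x_i)-w(x_{i'})|\ge C^{-1}\ell^{3.1\kappa}-C\ell^{3.7\kappa}\ge2\ell^{4\kappa}.\tag{4.2}$$

### 4.2. Passage to jets

Identify a jet with its Taylor polynomial $\Psi$ of degree $k$. Let $F$ be the indicator function of the set of $\Psi\in\mathcal J$ satisfying:

- (a) $|\partial^a\Psi(0)|\le C_1\ell^{-(1-\kappa)|a|}$ for $|a|\le k$, with $C_1$ large;
- (b) the points $\Psi(y_1),\dots,\Psi(y_n)$ are at mutual distance at least $\ell^{4\kappa}$;
- (c) $(\Psi(y_i),d\Psi(y_i))$ is within $\ell^{m-3}$ of $S_i$, for each $i$.

Consider the elements $(\tau,J)\in U$ whose $m$-jet is within $\ell^m$ of the identity. They have measure at least $C^{-1}\ell^{mD_m}$, where $D_m=D+\dim\mathcal G_m$. The point $w\cdot(x_0+\tau,J)$ is the jet of
$$y\mapsto w(x_0+\tau+J(y)).$$

By (4.1), the 1-jet of this map at $y_i$ differs from that of $w$ at $x_i$ by $O(\ell^{m-2})$. Replacing the map by its Taylor polynomial adds an error $O(\ell^{\kappa(k+1)-1})$, which is $O(\ell^{m-1})$ since $\kappa k\ge m$. Hence, on the event in the lemma and the event of §4.1, we have $F(w\cdot(x_0+\tau,J))=1$ for all these $(\tau,J)$.

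Let $p_*$ be the probability of the intersection of the two events. Hypothesis 3 gives
$$C^{-1}\ell^{mD_m}p_*\le\int_{U(x_0,\mathrm{id})}P^TF\le|U|\,8^T\|F\|_U.\tag{4.3}$$

### 4.3. Interpolation

Put $s=\ell^{4\kappa}$. Let $\mathcal B$ be the ball of radius $s^{3n+1}$ in the space of real polynomials of degree at most $3n$. For $p\in\mathcal B$, let $t_p$ be the time-one Hamiltonian map of $p$, cut off outside a large ball.

The map $t_p$ preserves Haar measure on $\mathcal J$ and is close to the identity. So $t_p^{-1}(U\xi)\subset U'\xi$ for a fixed compact set $U'$. Averaging over $p$ gives
$$\|F\|_U\le C\sup_{\Phi\in\mathcal J}\frac1{|\mathcal B|}\int_{\mathcal B}F(t_p\cdot\Phi)\,dp.\tag{4.4}$$

Fix $\Phi$ for which the integrand is not identically zero. Then $\Phi$ satisfies (a) with another constant. Therefore the Taylor polynomial of $t_p\circ\Phi$ and the map $t_p\circ\Phi$ have the same 1-jet at $y_i$, up to $O(\ell^{m-1})$.

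By (b), the points $z_i=\Phi(y_i)$ are at mutual distance at least $s/C$. By (c), each $d\Phi(y_i)$ is within $O(\ell^{m-3})$ of a symplectic matrix $B^{(i)}$. Since $\ell^{m-4}\le r$, the equality $F(t_p\cdot\Phi)=1$ implies
$$(t_p(z_i),\,dt_p(z_i)B^{(i)})\in S_i^+,\qquad1\le i\le n.\tag{4.5}$$

Consider the map $\Theta(p)=(t_p(z_i),dt_p(z_i))_{i\le n}$. It takes values in a manifold of dimension $nD'$, where $D'=D+\dim Sp(D,\mathbb R)$, and it has bounded second derivatives. Its differential at $0$ records the first and second derivatives of $p$ at the $z_i$.

These derivatives can be prescribed freely. Use sums of polynomials $q_i\prod_{i'\ne i}l_{ii'}^3$, where $q_i$ is quadratic and $l_{ii'}$ is affine with $l_{ii'}(z_i)=1$ and $l_{ii'}(z_{i'})=0$. Thus $d\Theta(0)$ has a right inverse of norm $O(s^{-3n})$.

On $\mathcal B$ we have $d\Theta=d\Theta(0)+O(s^{3n+1})$. So, on each slice of $\mathcal B$ orthogonal to $\ker d\Theta(0)$, the map $\Theta$ is injective with Jacobian at least $C^{-1}s^{3n\cdot nD'}$. By Fubini's theorem and the right invariance of Haar measure, the proportion of $p\in\mathcal B$ satisfying (4.5) is at most
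$$Cs^{-(6n+1)nD'}\prod_i|S_i^+|\le C\ell^{-1}h^{n\beta/2}.$$
The last inequality uses the choice of $\kappa$ in §7.

Finally, $8^T\le C\ell^{-3/L}$ and $h\le\ell^{1/\alpha}$. Combining (4.3) and (4.4),
$$p_*\le C\ell^{-mD_m-3/L-1+n\beta/(2\alpha)}\le C\ell$$
by the choice of $n$. ∎

## 5. Construction of the random operator: Proof of Proposition 2.2

### 5.1. The model

Let $I=(-\frac12,\frac12)^D$, and let $I_\eta$ be the set of points of $I$ at distance greater than $\eta$ from its boundary. For $A\in\Sigma$ and $j\in\mathbb Z^D$, put $b_{A,j}(x)=Ax-j$, and define the *piece*
$$\mathcal D_{A,j}=I_\eta\cap b_{A,j}^{-1}(I_\eta).$$
For fixed $A$, the pieces are separated by at least $\eta/C$, and so are their images.

Let $\mathcal V$ be a ball of polynomials of degree at most $k+1$ vanishing at $0$. We take it very small compared with $\eta$ and $\eta_0$. Choose $p,p'\in\mathcal V$ and $A\in\Sigma$ independently and uniformly. The *model map* is
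$$g^0=t_p\,b_{A,j}\,t_{p'}^{-1}\quad\text{on }\mathcal D_{A,j}.$$

A *$\delta$-realization* replaces each branch of $g^0$ by a symplectic map within $\delta$ of it in $C^{k+1}$ on a fixed large ball, using only finitely many maps in all. We symmetrize it as follows. With probability $1/2$, use instead the inverse of the realization attached to $(p',A^{-1},p)$, defined on the image of that realization.

The resulting random map $g$ has the same law as $g^{-1}$. For small $\delta$ it is injective and satisfies hypothesis 2 of Theorem 3.1.

### 5.2. Verification of hypothesis 3

For $y$ in a bounded set, consider the map
$$\Phi_y(p)=(t_p(y)-y,\,j_yt_p)\in\mathcal J .$$
Its differential at $0$ re-expands $p$ at $y$, and is an isomorphism. Since $\mathcal V$ is small, $\Phi_y$ is a diffeomorphism on $\mathcal V$ whose Jacobian varies by a factor of at most $2$.

Choose a ball $U$ so small that $|U^{-1}\Phi_y(\mathcal V)|\le2|\Phi_y(\mathcal V)|$ for all such $y$. By Fubini's theorem, $\int_{Z\xi}F\le|U^{-1}Z|\,\|F\|_U$ for every measurable $Z\subset\mathcal J$. Consequently
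$$\frac1{|\mathcal V|}\int_{\mathcal V}F(t_p\cdot\xi)\,dp\le4\|F\|_U\tag{5.1}$$
for every $\xi$ over that bounded set.

Shrink $U$ so that, for given $\xi$ and $A$, the set $U\xi$ lies over at most one piece of $g$, independent of $p$ and $p'$. There we can write $g=g^0\circ e$, where $g^0$ is the corresponding branch and $e$ is $O(\delta)$-close to the identity in $C^k$.

For small $\delta$ we have $e\cdot(U\xi)\subset U'\xi$, where $U'$ is fixed and $|U'|\le2|U|$. Since $e$ preserves Haar measure,
$$\int_{U\xi}1_{\mathcal D_g}F(g\cdot\zeta)\,d\zeta\le\int_{U'\xi}F(g^0\cdot\zeta)\,d\zeta .$$
Averaging first over $p$ and using (5.1), we get $\|PF\|_U\le8\|F\|_U$.

### 5.3. Realization by words

Take symplectic coordinates centered at $\rho$. Let $\mathfrak L$ be the Lie algebra generated by the $a_i$, and let $S^j$ denote the homogeneous polynomials of degree $j$.

By hypothesis, the leading terms of elements of $\mathfrak L$ include $S^1$, $S^2$ and $S^3$. For $j\ge1$, the span of $\{S^3,S^j\}$ is a non-zero $Sp$-invariant subspace of the irreducible module $S^{j+1}$, and so equals it. Hence $\mathfrak L$ contains, modulo constants, elements with any prescribed finite Taylor polynomial.

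Rescale by $z=\sigma z'$. This replaces $h$ by $h/\sigma^2$ and a Hamiltonian $a$ by $\sigma^{-2}a(\sigma\,\cdot)$. Let $q=\sum q_az^a$ be a polynomial of degree $N'$ with $q(0)=0$. Choose $\phi_a\in\mathfrak L$ equal to $z^a+O(|z|^{N'+1})$ modulo constants. The rescaling of $\sum\sigma^{2-|a|}q_a\phi_a$ is then $q+O(\sigma)$ in $C^\infty_{loc}$, modulo constants.

The model branches, and all translations, are finite compositions of flows of polynomial Hamiltonians. So any finite list of them is approximated, for small $\sigma$, by compositions of flows of elements of $\mathfrak L$.

By the Trotter and commutator product formulas, these are in turn approximated by compositions of flows of the $a_i$. Finally,
$$g_{i,\epsilon}^{\lfloor t/\epsilon\rfloor}\to\exp(tX_{a_i})\quad\text{in }C^\infty\text{ as }\epsilon\to0.$$
For small $\sigma$, all intermediate orbits remain in $\mathcal O$.

We conclude that there are $\sigma$ and $\epsilon_0$ such that, for every $\epsilon<\epsilon_0$, words in the $g_{i,\epsilon}^{\pm1}$ provide:

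- a $\delta$-realization of the model;
- approximations to within $\eta$ of any prescribed finite list of translations.

For fixed $\epsilon$ only finitely many words are used. So both properties survive small perturbations of the $g_{i,\epsilon}$.

### 5.4. Conclusion

Let $\nu$ be a semiclassical measure of $v_h$ in the rescaled coordinates. Each of our words is quantized by an FIO with unimodular symbol that fixes $v_h$ microlocally modulo $o(1)$. In particular, $\nu$ is invariant under these words.

Let $Z$ be the part of $I$ within $O(\eta)$ of a given hyperplane. It has at least $1/(C\eta)$ translates inside $4I$ that remain disjoint when the translations are approximated. So $\nu(Z)\le C\eta\,\nu(4I)$. Moving a finite cover of $4I$ into $I$ gives $\nu(4I)\le C\nu(I)$. Thus
$$\nu(Z)\le C\eta\,\nu(I),\tag{5.2}$$
with $C$ depending only on $d$ and $\Sigma$.

On each piece, compose the FIO of the realizing word with a microlocal cutoff. We take the cutoff to lie between $0$ and $1$, to be supported in the piece, and to equal $1$ at distance more than $\eta$ from its boundary. Let $\hat g$ be the sum over the pieces, and use adjoints for the inverse maps. Since the pieces and their images are disjoint, $\|\hat g\|\le1+o(1)$, and we normalize so that $\|\hat g\|\le1$. Theorem 3.1 then applies.

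Let $\chi\in C_c^\infty(I)$ satisfy $0\le\chi\le1$ and $\chi=1$ on $I_{\eta/2}$. Put $v'=Op_h(\chi)v_h$. By Egorov's theorem and invariance, $\langle\hat gv',v'\rangle$ converges to the $\nu$-integral of the sum of the cutoffs.

That sum equals $1$ on $I$, except within $O(\eta)$ of finitely many hyperplanes determined by $\Sigma$. By (5.2),
$$(1-C\eta)\,\nu(I)\le\lim\langle\mathcal Av',v'\rangle\le(1-c)\,\nu(I).$$
We fix $\eta<c/C$ at the outset. Then $\nu(I)=0$, which proves Proposition 2.2 with $\mathcal O'=\sigma I$. ∎

## 6. The bracket condition: Proofs of Proposition 3 and Theorem 4

### 6.1. Proof of Proposition 3

First suppose that the metric on $Y$ has constant coefficients. After a linear change of variables it is Euclidean. Put $\mathbf v=\eta/\gamma$, which is a system of coordinates on the unit ball.

*Step 1: the functions $\varphi(y)\gamma$, with $\varphi$ arbitrary, are generating at every point.* Let $\mathfrak B$ be the space of functions $b(\eta)$ such that $\varphi b$ lies in their Lie algebra for every $\varphi$. The identity
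$$\{\varphi b,\,y_jb'\}-\{y_j\varphi b,\,b'\}=\varphi\,\partial_{\eta_j}(bb')$$
shows that $\partial_{\eta_j}(bb')\in\mathfrak B$ whenever $b,b'\in\mathfrak B$. Now
$$\partial_{\eta_j}\gamma^2=-2\gamma\mathbf v_j,\qquad\partial_{\eta_j}(\gamma\eta_i)=\gamma(\delta_{ij}-\mathbf v_i\mathbf v_j).$$
So $\mathfrak B$ contains $\gamma$ times every polynomial of degree at most two in $\mathbf v$. Products of these functions span all 4-jets at a given point, and their derivatives span all 3-jets. This proves the claim. The argument uses only jets of $\varphi\gamma$ of some fixed order $N_0$.

*Step 2: two functions suffice.* Let
$$f=\sum_{\mathbf k\in\mathcal K}\cos(\mathbf k\cdot y+\vartheta_{\mathbf k}),$$
where $\mathcal K$ is a large finite set of vectors with algebraically independent coordinates, and the phases are arbitrary. Bracketing with $\gamma$ acts as $\mp\mathbf v\cdot\partial_y$. So the complexified Lie algebra generated by $\gamma$ and $f\gamma$ contains $\gamma\,q(\mathbf v\cdot\partial_y)f$ for every polynomial $q$.

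Fix $\mathbf v_0\ne0$. Call $\mathbf k$ *isolated* if $\mathbf k\cdot\mathbf v_0$ is non-zero and differs from $\pm\mathbf k'\cdot\mathbf v_0$ for all $\mathbf k'\ne\mathbf k$. All but at most $2(d-1)$ elements of $\mathcal K$ are isolated. Otherwise we could choose $d$ relations, each involving a new $\mathbf k$, and $\mathbf v_0$ would be annihilated by $d$ independent vectors.

By Hermite interpolation in $q$, the algebra contains $\gamma e^{i\mathbf k\cdot y}$, to order $N_0$ at our point, for each isolated $\mathbf k$. When $\mathcal K$ is large, the isolated vectors lie on no algebraic hypersurface of degree $N_0$. So these exponentials span all $N_0$-jets in $y$, and Step 1 applies.

For a general metric, use $f(y/\sigma)$. After rescaling $y$ about any point, the metric tends to a constant one as $\sigma\to0$. The generating condition is open, and the base points, covectors and phases range over a compact set. So the condition holds on $K$ for small $\sigma$, and it is open in $f$. ∎

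### 6.2. Proof of Theorem 4

Put $a=(f_1-f_0)\gamma$. Let $\rho\in B^*Y$ be a point whose upward lift is periodic, and let $\mathcal P$ be the return map over two periods. It is hyperbolic at $\rho$, with multipliers $\omega^{\pm1}$ and $\omega>1$.

**Lemma 6.1.** *One can choose $\rho$ so that finitely many of the functions $a\circ\mathcal P^j$ are generating at $\rho$.*

*Proof.* Use formal symplectic coordinates $(x,\xi)$ that put $\mathcal P$ in Birkhoff normal form. On 3-jets, the monomial $x^p\xi^q$ lies in the generalized eigenspace of $\mathcal P^*$ with eigenvalue $\omega^{p-q}$. The span of the 3-jets of the $a\circ\mathcal P^j$ splits into such eigenspaces.

Suppose that the coefficients of $x,x^2,x^3,\xi,\xi^2$ in $a$ are all non-zero. Then this span contains elements with these five leading terms. Their brackets give all leading terms of degree at most three, and the lemma follows.

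These coefficients are, up to non-zero factors, the derivatives of $a$ along the unstable and stable curves of $\rho$, in the parameters that linearize $\mathcal P$. We use two facts about Anosov geodesic flows on surfaces.

- The strong stable and unstable leaves have parametrizations that linearize the flow, with unit speed at the base point and uniformly bounded derivatives [GK].
- Non-zero stable and unstable Jacobi fields never vanish [E].

Let $y_0$ be the point in the hypothesis. Since the curvature there is non-zero, $s$ has a non-degenerate extremum along each geodesic close to the tangent geodesic at $y_0$. Say it is a minimum; the other case is the same. Let its value be $-\mathfrak d$ and its position $y_*$. Both are smooth functions of the geodesic.

For $\mathfrak d>0$, the upward crossing point and the value of $\gamma$ there are smooth functions of $(y_*,\sqrt{\mathfrak d})$. Moreover
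$$a=\sqrt{\mathfrak d}\;B(y_*,\sqrt{\mathfrak d}),\qquad B\text{ smooth},\quad B(y_0,0)\ne0 .$$

Along a stable or unstable leaf, the derivative $\mathfrak d'$ is the normal component of the Jacobi field at the extremum, up to sign. So it is bounded away from zero. For $j=1,2,3$, the $j$-th derivative of $a$ along the leaf is therefore
$$\tfrac12\big(\tfrac12-1\big)\cdots\big(\tfrac12-j+1\big)\,B\,(\mathfrak d')^j\,\mathfrak d^{1/2-j}\big(1+O(\sqrt{\mathfrak d})\big).$$
This is non-zero for small $\mathfrak d>0$. Closed geodesics are dense, so we can choose one close to the tangent geodesic with $\mathfrak d>0$. ∎

Fix such a $\rho$. Suppose that the Dirichlet data of a sequence of eigenfunctions tend to zero on both sheets. As in §2, $v_+$ is invariant modulo $o(1)$ under an FIO quantizing a map
$$g_\epsilon=\mathrm{id}-2\epsilon X_a+O(\epsilon^2).$$

By Lemma 2.1(b), $v_+$ is also invariant near $\rho$ under an FIO with unimodular symbol quantizing $\mathcal P$. Hence it is invariant under quantizations of
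$$\mathcal P^{-j}g_\epsilon\mathcal P^j=\mathrm{id}-2\epsilon X_{a\circ\mathcal P^j}+O(\epsilon^2).$$

By Lemma 6.1 and Proposition 2.2, $v_+=o(1)$ near $\rho$, provided $\epsilon$ is below a threshold that does not depend on the sequence. By Lemma 2.1(a), a semiclassical measure of the sequence then vanishes on an open subset of $S^*M$.

But every semiclassical measure on an Anosov surface has support equal to $S^*M$, by Dyatlov, Jin and Nonnenmacher [DJN, Theorem 3]. This contradiction proves Theorem 4. ∎

## 7. Notational appendix

The parameters of §§3–4 are chosen in the following order. All depend only on $d$ and $\Sigma$.

1. $\beta>0$ is small in terms of $d$, $\Lambda$ and $L$. Then $\alpha>0$ is small in terms of $\beta$.
2. $m$ is an integer with $m\ge5+2(d+4)/\alpha$, so that $\ell^{m-4}\le r$.
3. $n$ satisfies $n\beta/(2\alpha)\ge mD_m+3/L+2$.
4. $\kappa>0$ is small in terms of $\alpha$, and satisfies $4\kappa(6n+1)nD'\le1$.
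5. $k=\lceil m/\kappa\rceil$, and $\eta_0$ is given by Lemma 3.3 with $\delta=\kappa L/10$.
6. $c_J=\min(\beta,c_*)$. Finally, $c$ is determined by (3.3).

In §5 we then choose, in order: $\eta$, the ball $\mathcal V$, the neighborhood $U$, the accuracy $\delta$, the scale $\sigma$, and $\epsilon_0$.
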